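# Arcs and the quantum cohomology of a small resolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\to Z$ be a crepant resolution whose exceptional locus has codimension at least two. We show that genus zero Gromov–Witten invariants of its exceptional curves are governed by a finitely generated module built from cycles in the arc space. As a result the $J$-function satisfies differential equations with polynomial coefficients, and the Yukawa couplings are rational functions. Nothing is assumed about the dimension, the fibers or the singularities of the flop. We deduce that the equivariant quantum cohomology of every conical symplectic resolution has rational structure constants, which proves the rationality part of a conjecture of Okounkov.

## 1. Introduction

Let $Z$ be a normal quasi-projective complex variety of dimension $n$. Let $\pi:X\to Z$ be a projective birational morphism with $X$ smooth, and let $E\subset X$ be its exceptional locus. We call $\pi$ a **small crepant resolution** if $E$ has codimension at least $2$ and $K_X$ has degree zero on every contracted curve. Every flopping contraction of a smooth variety is of this kind.

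Two sorts of curves are attached to $\pi$. There are the rational curves in its fibers, which are counted by Gromov–Witten invariants, and there are the formal arcs. Codimensions in the arc space compute discrepancies [EMY]. For a canonical isolated singularity, McLean [M1] showed that the minimal discrepancy is also determined by indices of Reeb orbits on the link. He then asked how pseudo-holomorphic curves near a singularity are related to its arcs. In this paper we give such a relation for the curves in a small crepant resolution. It concerns cycles rather than dimensions, and it forces the curve counts to satisfy finite recursions.

Let $P$ be the monoid of numerical classes generated by the contracted curves. Let $R=\mathbb Q[P]$, with monomials $Q^\beta$, and let $\Lambda$ be its completion. The **exceptional quantum product** on $H^*(X;\Lambda)$ is
$$\alpha*\alpha'=\sum_{\beta\in P}Q^\beta\,(\mathrm{ev}_3)_*\big(\mathrm{ev}_1^*\alpha\cdot \mathrm{ev}_2^*\alpha'\cap[\overline M_{0,3}(X,\beta)]^{\mathrm{vir}}\big).$$
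This makes sense because $\mathrm{ev}_3$ is proper. For a divisor $D$ define $\partial_DQ^\beta=(D\cdot\beta)Q^\beta$ and $\nabla_D=z\partial_D+D*$. The linear relations among the elements $\nabla_{D_1}\cdots\nabla_{D_k}1$ are the differential equations satisfied by Givental's $J$-function. Contracted curves of every degree have the same virtual dimension, so a priori the coefficients of these equations are infinite series.

Our main theorem is:

**Theorem 1.1.** *Let $\pi:X\to Z$ be a small crepant resolution.*

1. *The elements $\nabla_{D_1}\cdots\nabla_{D_k}1$, for all $k\ge0$ and all divisors $D_i$, span an $R[z]$-module of finite rank. If $X$ is projective, the rank is at most $\dim H^{\mathrm{even}}(X;\mathbb Q)$.*
2. *If $X$ is projective, every Yukawa coupling $\int_XD_1*\cdots*D_n$ is a rational function of $Q$.*

In particular, for each $D$ there is a non-trivial equation $\sum_jp_j(Q,z)\nabla_D^j1=0$ with polynomial coefficients. Mirror symmetry predicts such equations, as the Picard–Fuchs equations of a mirror family. We obtain them without having a mirror.

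The individual structure constants need not be rational. For the total space of $\mathcal O(-2)^{\oplus2}\to\mathbb P^3$, the toric mirror theorem gives $H*H=\sum_d\binom{2d}{d}^2Q^d\,H^2$. They are rational when $\pi$ is small in the stronger sense of Goresky and MacPherson. Let $\mathbf H\subset H^*(X;\mathbb Q)$ be the image of the cohomology of a smooth projective compactification of $X$.

**Theorem 1.2.** *Suppose in addition that $\dim E\times_ZE<n$. Then there is $\delta\in R$ with constant term $1$ such that $\delta\cdot(\alpha*\alpha')\in\mathbf H\otimes R$ for all $\alpha,\alpha'\in\mathbf H$.*

Statements of this kind begin with the multiple cover formula of Aspinwall and Morrison [AM]. They were proved for threefolds by Li and Ruan [LR], and for ordinary flops by Lee, Lin, Qu and Wang [LLW, LLQW]. In toric situations they follow from mirror theorems; see [CIJ], and [CCL] for a toric case in which the flop is singular. All of these proofs use an explicit local model. McLean [M2] compared the quantum products of birational Calabi–Yau manifolds without a model, but his comparison takes place over Novikov rings and gives no equations for the series.

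Symplectic resolutions usually contract divisors, but their deformations satisfy the hypothesis of Theorem 1.2. This gives the following corollary; the definitions are in Section 6.

**Corollary 1.3.** *The structure constants of the equivariant small quantum cohomology ring of any conical symplectic resolution are rational functions of $Q$.*

Okounkov [O, §2.3] conjectured that quantum multiplication by a divisor on such a variety is rational, with simple poles along finitely many subgroups $Q^\beta=1$. This is known for Springer resolutions [BMO], hypertoric varieties [MSh] and quiver varieties [MO], by computations that use a torus preserving the symplectic form. Corollary 1.3 needs no such torus, and it covers all classes and not just divisors.

We do not prove the part of that conjecture which locates the poles. Outside the symplectic case we do not treat crepant resolutions that contract a divisor, where a mirror map intervenes. Our answer to McLean's question concerns closed curves in the resolution, and not curves in the symplectization of the link.

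Three earlier ideas enter the proof. Givental [G1] proposed that quantum cohomology should be described by cycles of holomorphic discs in a loop space. Grinberg, Kazhdan and Drinfeld [GK, Dr] showed that arc spaces have finite dimensional local models, and Section 3 adapts Drinfeld's equations. Perturbing curves off a locus of complex codimension two is a key step in [M2]. What is new is the finiteness statement, Proposition 5.2.

This paper is structured as follows. Section 2 fixes notation and sketches the proof. Section 3 studies limits of holomorphic discs when bubbles form. Section 4 counts perturbed spheres whose germ at a point lies in a given cycle of arcs, and shows that these counts respect such limits. Section 5 proves Theorems 1.1 and 1.2. Section 6 proves Corollary 1.3.

## 2. Basic Notions and a Sketch of the Proof

### 2.1. Basic Notions

Cohomology and cycles have rational coefficients. Dimensions are complex unless we say otherwise.

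**Curve classes.** Extend $\pi$ to a morphism $\overline X\to\overline Z$ of projective varieties, with $\overline X$ smooth and $X$ the preimage of $Z$. Choose very ample line bundles $L_1,\dots,L_\kappa$ spanning $NS(\overline X)_{\mathbb Q}$, and non-zero sections $\sigma_i$ of $L_i$. The **class** of a sphere in $\overline X$ is its vector of degrees, so $P\subset\mathbb N^\kappa$. Let $\mathfrak m\subset R$ be the ideal generated by the $Q^\beta$ with $\beta\ne0$. By the base point free theorem [KM, Theorem 3.24], $K_X$ is the pullback of a line bundle on $Z$.

**Arcs.** To keep track of $z$ we let the domain of an arc vary. Let $B=\mathbb P^a$, $\mathcal L=\mathcal O_B(1)$ and $z=c_1(\mathcal L)$. An **arc** is a point $b\in B$ together with a formal map $(\mathcal L_b,0)\to X$. Let $\mathcal J$ be the space of arcs and $\mathcal J_N$ the space of their $N$-jets. Then $\mathcal J_0=B\times X$, and each $\mathcal J_{N+1}\to\mathcal J_N$ is an affine bundle.

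Let $T$ be a smooth projective variety. A **cylinder** in $T\times\mathcal J$ is the preimage of a constructible subset of some $T\times\mathcal J_N$. Its codimension, its smooth points and its rational functions are those of this subset, for $N$ large. A **cycle** is a finite linear combination of closed irreducible cylinders. The arcs along which a non-zero ideal vanishes to order greater than $d$ form a cylinder, and its codimension tends to infinity with $d$ (see [ELM]).

Define an ideal $\mathfrak b\subset\mathcal O_X$ by requiring that $\mathfrak b\otimes L_1^{-1}$ be the image of $\pi^*\pi_*L_1^{-1}\to L_1^{-1}$. It is non-zero because $\pi$ is birational. The **depth** of an arc is the order of vanishing of $\mathfrak b$ along it. The depth of an irreducible cylinder is the depth of its general arc, which is the least depth occurring in it.

**Constraints.** We use four kinds of conditions on a triple $(p,b,u)$. Here $p\in T$, $b\in B$, and $u$ is a holomorphic map to $X$ from a neighborhood of $0\in\mathcal L_b$. Each condition has a codimension $k$. The last three depend on a parameter $w\ne0$.

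* **(C0)** The arc $(p,b,u)$ lies in a closed irreducible cylinder $C$ of codimension $k$.
* **(C1)** The arc $(p,b,u)$ lies in $V_w$. Here $V$ is a closed irreducible cylinder of codimension $k-1$, $f$ is a non-constant rational function on $V$, and $V_w$ is the fiber over $w\in\mathbb P^1$ of the closure of the graph of $f$.
* **(C2)** $T$ is a point and $u(ws_j(b))\in D_j$ for $1\le j\le k$. Here the $D_j\subset\overline X$ are smooth divisors with normal crossings, and the $s_j\in H^0(\mathcal L)$ are linearly independent.
* **(C3)** $B$ is a point, $T=\overline X\times\overline X$, and $p=(u(0),u(w))$. Here $k=2n$ and we put $s_1=1$. We use (C3) only when $\dim E\times_ZE<n$.

A solution is **regular** unless it lies at a singular point of $C$ or $V_w$.

**Pseudocycles.** Let $\mathrm{ev}:M\to W$ be a smooth map of oriented manifolds, where $M$ has real dimension $d$. Its **limit set** $\Omega\subset W$ consists of the limits of $\mathrm{ev}$ along sequences leaving every compact subset of $M$. We call $\mathrm{ev}$ a **pseudocycle** if $\Omega$ is covered by countably many smooth images of manifolds of real dimension at most $d-2$.

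A pseudocycle is proper over $W\setminus\Omega$, so it defines a class in $H_d^{BM}(W\setminus\Omega)=H^{BM}_d(W)$. We view this as a cohomology class. It is determined by its intersection numbers with generic maps from closed oriented manifolds. Suppose that $\mathrm{ev}$ is transverse to a closed oriented submanifold $W'$ of real codimension $c$, and that $\Omega\cap W'$ has real dimension at most $d-c-2$. Then $\mathrm{ev}^{-1}(W')$ represents the restriction of this class to $W'$, because this is true away from $\Omega$.

### 2.2. Sketch of the proof

To a cycle $C$ we attach a series $\phi(C)$ of cohomology classes. It counts perturbed holomorphic spheres whose germ at $0$ lies in $C$. Suppose that $C$ moves in a pencil. The count is constant, but at a special member some spheres acquire a bubble at $0$. A rational equivalence therefore gives a relation
$$\phi(\operatorname{div}f)=\sum_{\beta\ne0}Q^\beta\phi(C_\beta).$$
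The sum is finite. Moreover, by Rouché's theorem, the cycles $C_\beta$ are strictly deeper than the cycle we started from. Very deep cycles are not met by any sphere. So by descending induction on depth the classes $\phi(C)$ span a finitely generated $R$-module, and the determinant trick bounds its rank. Quantum products lie in this module, because their marked points can be collided.

For example, let $\ell$ be a $(-1,-1)$-curve in a threefold, with homogeneous coordinates $(x_1,x_2;y_1,y_2)$ near $\ell=\{y=0\}$. A disc $(x(t);y(t))$ bubbles when $x(0)$ tends to $0$. The limit disc is $(x/t;ty)$, which passes through $\ell$. Let $C$ be the cylinder of arcs through $\ell$. Moving $\ell$ off itself gives $\phi(C)=[\ell]+Q\phi(C)$. Colliding two divisors $H$ with $H\cdot\ell=1$ gives $H*H=H^2+Q\phi(C)$. Hence $H*H=H^2+\frac{Q}{1-Q}[\ell]$, which is the formula of [AM].

## 3. Limits of Holomorphic Discs

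### 3.1. Charts

**Lemma 3.1.** *The variety $Z$ is covered by finitely many affine open sets $U$ with the following properties. The bundle $K_X$ is trivial on $X_U=\pi^{-1}(U)$. There is a finite birational map $(x,y):U\to Y=\{F=0\}\subset\mathbb C^n\times\mathbb C$, with $F$ monic in $y$. The function $g=\partial F/\partial y$ vanishes on $E\cap X_U$ and on the zeros of each $\sigma_i$ in $X_U$.*

*Proof.* Take $U$ small enough for the first property. Choose a Noether normalization $x:U\to\mathbb C^n$ of degree $d\ge2$ and a primitive element $y\in\mathcal O(U)$. Replacing $y$ by $\lambda(x)y$, for a non-zero polynomial $\lambda$, multiplies $g$ by $\lambda^{d-1}$. Choose $\lambda$ to vanish on the images of $E$ and of the zeros of the $\sigma_i$. ∎

The map $X_U\to Y$ is proper. Over $\{g\ne0\}$ it is an isomorphism, and there $x$ is étale. A **chart** is such a set $U$, together with one of the standard affine open sets $B_0\subset B$ and its trivialization of $\mathcal L$.

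Let $\Delta\subset\mathbb C$ be a closed disc centered at $0$, with coordinate $t$. Let $\mathcal O$ be the Banach space of continuous functions on $\Delta$ that are holomorphic inside. The maps $\Delta\to X$ of the same kind form a second countable complex Banach manifold $\mathrm{Hol}(\Delta,X)$ [Fo]. The solutions of any constraint form a finite union of submanifolds of codimension at least $k$ in $\mathbb C\times T\times B_0\times\mathrm{Hol}(\Delta,X)$.

A **disc** is a map $u\in\mathrm{Hol}(\Delta,X_U)$ such that $g\circ u$ has no zeros on $\partial\Delta$. Its **type** $\mu(u)\in\mathbb N^\kappa$ records the number of zeros of each $\sigma_i\circ u$. We say that discs $u_i$ converge **weakly** to $\gamma$ if they converge uniformly on $\partial\Delta$. By the maximum principle, $\pi\circ u_i$ then converges uniformly on $\Delta$. Weak convergence allows bubbling in $X$, and the type need not be preserved.

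**Lemma 3.2.** *Suppose that $u_i\to\gamma$ weakly, that $g\circ\gamma$ has no zeros in $\Delta\setminus0$, and that $\mu(u_i)=\mu(\gamma)+\beta$ with $\beta\in P\setminus0$. Then $\operatorname{depth}\gamma>\operatorname{depth}u_i$ for large $i$.*

*Proof.* Choose a section $s$ of $L_1^{-1}$ over $X_U$ such that $s\circ\gamma$ vanishes at $0$ to order $\operatorname{depth}\gamma$. Shrink $\Delta$ so that it has no other zero. This does not change the types for large $i$, since the zeros of $g\circ u_i$ tend to $0$.

The product $s\sigma_1$ is a regular function on $U$. By Rouché's theorem it has the same number of zeros on $u_i$ as on $\gamma$. So $s\circ u_i$ has $\operatorname{depth}\gamma-L_1\cdot\beta$ zeros, and this number is at least $\operatorname{depth}u_i$. ∎

### 3.2. A Finite Dimensional Model

Fix a chart, a constraint and integers $e\ge0$, $m\ge2$. For a monic polynomial $q(t)$ of degree $e$ put
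$$\theta=t\prod_j(t-ws_j(b)),\qquad h=(\theta q)^m.$$
For (C0) and (C1) the product is empty. Let $\mathbb A$ be the affine space of tuples $\xi=(w,b,q,\bar x,\bar y)$, where $\bar x\in\mathbb C[t]^n$ has degree less than $\deg qh$ and $\bar y\in\mathbb C[t]$ has degree less than $\deg h$. Define a locally closed subset $\mathcal W\subset\mathbb A$ by
$$q\mid g(\bar x,\bar y),\qquad g(\bar x,\bar y)/q\ \text{ is coprime to }h,\qquad qh\mid F(\bar x,\bar y).$$

Let $\gamma$ be a disc such that $g\circ\gamma$ vanishes to order $e$ at $0$ and nowhere else, and let $b_0\in B_0$. For $(w,b,u)$ weakly close to $(0,b_0,\gamma)$, let $q$ be the monic polynomial with the same zeros as $g\circ u$. Division with remainder gives
$$x\circ u=\bar x+qh\,x_\infty,\qquad y\circ u\equiv\bar y\pmod h .$$
Taylor expansion of $F(x\circ u,y\circ u)=0$ shows that $\xi=(w,b,q,\bar x,\bar y)$ lies in $\mathcal W$. Put $\Theta(w,b,u)=(\xi,x_\infty)$. We write $\xi(\gamma)$ for the value of $\xi$ at $(0,b_0,\gamma)$. It is a regular function of a finite jet on the cylinder $\{\operatorname{ord}g=e\}$.

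**Lemma 3.3.** *The following hold near $(0,b_0,\gamma)$.*

1. *For the weak topology, $\Theta$ is a homeomorphism onto an open subset of $\mathcal W\times\mathcal O^n$.*
2. *For the manifold structure of $\mathrm{Hol}(\Delta,X)$, $\Theta$ is a holomorphic immersion into $\mathbb A\times\mathcal O^n$. Its codimension $c$ is finite and is the same for discs of all types.*
3. *For $m$ large there are finitely many disjoint constructible sets $\mathcal A_\mu\subset T\times\mathcal W$, independent of $\gamma$ and $\Delta$, such that $(w,p,b,u)$ is a solution of type $\mu$ if and only if $(p,\xi)\in\mathcal A_\mu$.*
4. *Near $T\times\{\xi(\gamma)\}$, each $\mathcal A_\mu$ has codimension at least $c+k$ in $T\times\mathbb A$.*

*Proof.* (1) The map $\Theta$ is continuous, since $q$ and the remainders are given by contour integrals. We construct its inverse. Given $(\xi,x_\infty)$, put $x=\bar x+qhx_\infty$ and look for a root of $F(x,\cdot)$ of the form $y=\bar y+h\eta$. After dividing by $qh$ the equation becomes
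$$\frac{F(x,\bar y)}{qh}+\frac{g(x,\bar y)}{q}\,\eta+\frac hq\,\eta^2F_2(x,\bar y,h\eta)=0,$$
where $F_2$ is a polynomial. The coefficients are holomorphic in $t$ and continuous in $(\xi,x_\infty)$.

At $\Theta(0,b_0,\gamma)$ and $t=0$, the coefficient of $\eta$ is non-zero and $h/q$ vanishes. So the implicit function theorem gives a unique nearby solution on a small fixed disc around $0$. On the rest of $\Delta$ the root $y\circ\gamma$ is simple, so the solution extends uniquely and stays close to it. The resulting map $\Delta\to Y$ lifts uniquely to $X_U$ by properness. The function $g(x,y)$ is divisible by $q$ and has $e$ zeros, so $\Theta$ sends this lift to $(\xi,x_\infty)$.

(2) The same integrals show that $\Theta$ is holomorphic. We can use $(w,b,q,\bar y,x)$ as coordinates on $\mathbb A\times\mathcal O^n$. The derivative of $u\mapsto x\circ u$ is multiplication by a matrix whose determinant is $dx_1\wedge\dots\wedge dx_n$ along $u$. So it is injective, and the dimension of its cokernel is the number $r$ of zeros of this form on $u$.

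Since $K_X$ is trivial on $X_U$, the form is a regular function on $U$ times a nowhere vanishing form. By Rouché's theorem $r$ is constant near $\gamma$. Hence $c=r+e+\deg h$.

(3) The ratio of any section of $L_i$ to $\sigma_i$ is regular on $Y\setminus\{g=0\}$. So the projective embedding given by $L_i$ has the form $(g^d:f_1:f_2:\cdots)$ on $X_U$, for some polynomials $f_j(x,y)$, where $g^d$ corresponds to $\sigma_i$. The order of $g\circ u$ at any point is at most $e$. Therefore the $N$-jet of $u$ at a point, and the order of $\sigma_i\circ u$ there, are constructible functions of the $(N+de)$-jet of $(x,y)\circ u$.

For $m>N+de$, the point $\xi$ determines these jets at every root of $h$. These roots include the points where the constraint is imposed and all zeros of the $\sigma_i\circ u$. Chevalley's theorem now gives (3).

(4) Near $\Theta(0,b_0,\gamma)$, the set $\mathcal A_\mu\times\mathcal O^n$ is covered by countably many submanifolds of codimension at least $c+k$, by (1) and (2). By Baire's theorem it contains no submanifold of smaller codimension. ∎

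### 3.3. Limit Cycles

Choose $e_0$ so that the arcs with $\operatorname{ord}g>e_0$ in some chart form a cylinder of codimension greater than $n+a$ in $\mathcal J$. Call these arcs **negligible**. We only use the finitely many models with $e\le e_0$.

A non-negligible arc $(p,b,\gamma)$ is a **limit** of a constraint if, in some chart and on some disc $\Delta$ as in Section 3.2, there are solutions $(w_i,p_i,b_i,u_i)$ converging weakly to $(0,p,b,\gamma)$. It is a **bubbling limit** if moreover $\mu(u_i)\neq\mu(\gamma)$.

**Lemma 3.4.** *The bubbling limits of (C0) lie in a cylinder of codimension greater than $k$. The limits of (C1), (C2) or (C3) lie in a cylinder of codimension at least $k$.*

*Proof.* In the first case the sets $\mathcal A_\mu$ do not involve $w$, and we put $\mathcal G=\bigcup_\mu(\overline{\mathcal A}_\mu\setminus\mathcal A_\mu)\cap\{w=0\}$. In the second case they lie in $\{w\neq0\}$, and we put $\mathcal G=\bigcup_\mu\overline{\mathcal A}_\mu\cap\{w=0\}$. By Lemma 3.3(4), the codimension of $\mathcal G$ in $\{w=0\}$ is greater than $c+k$ in the first case and at least $c+k$ in the second.

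The limits in question lie in the cylinder
$$\Xi=\{(p,b,\gamma):\ \operatorname{ord}g\circ\gamma=e,\ (p,\xi(\gamma))\in\mathcal G\}.$$
Take a smooth locally closed cylinder of codimension $k'$ inside $\Xi$, and a convergent arc in it. The nearby discs whose arcs lie in this cylinder form a manifold of codimension $k'$. The map $\Theta$ immerses this manifold in $\mathcal G\times\mathcal O^n$, with codimension $c+k'$ in $\{w=0\}\times\mathcal O^n$. This gives the required bound on $k'$. ∎

Consider (C1), (C2) or (C3). Let $C'$ run over the irreducible components of codimension $k$ of the closures of the cylinders $\Xi$. For each $C'$ fix one model from which it arises, and let $G\subset T\times\mathbb A$ be the closure of its image.

The last proof shows that $G$ has codimension $c+k$ in $\{w=0\}$, and hence is a component of $\mathcal G$. So at a general point of $C'$ we have:

$(*)$ *The set $\mathcal G$ is locally equal to $G$ and is smooth, and $\Theta$ is a local biholomorphism from the manifold of discs with arc in $C'$ to $G\times\mathcal O^n$.*

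Let $\mu_0$ be the type of a general arc of $C'$. For $\beta\in P$, take the sum of the components of $\overline{\mathcal A}_{\mu_0+\beta}$ of codimension $c+k$ and intersect it with the divisor $\{w=0\}$. Let $m_\beta(C')$ be the multiplicity of $G$ in the result.

**Definition 3.5.** The **limit cycles** of the constraint are $C_\beta=\sum_{C'}m_\beta(C')\,C'$. The one exception is that for (C1) we define $C_0$ to be the fiber cycle $V_0$.

**Lemma 3.6.** *Only finitely many $C_\beta$ are non-zero. For (C1) and $\beta\ne0$, every component of $C_\beta$ is strictly deeper than $V$.*

*Proof.* There are finitely many $C'$ and finitely many types in each model. Suppose that $m_\beta(C')\neq0$. By Lemma 3.3(1), a general convergent arc of $C'$ is a weak limit of solutions of type $\mu_0+\beta$. For (C1) the arcs of these solutions lie in $V$, so Lemma 3.2 applies. ∎

## 4. Counting Spheres with a Prescribed Arc

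### 4.1. Perturbed Spheres

Let $\mathbf P\to B$ be the sphere bundle obtained by adding a section $\infty$ to $\mathcal L$, and let $\mathbb D\subset\mathcal L$ be a closed disc bundle. Choose a relatively compact open set $Z'\subset Z$ such that $X'=\pi^{-1}(Z')\hookrightarrow X$ is a homotopy equivalence. If $Z$ is projective, take $Z'=Z$.

A **perturbation** consists of almost complex structures $J_\zeta$ on $\overline X$ for $\zeta\in\mathbf P$, and an inhomogeneous term $\nu$ as in [RT]. We require that over $\mathbb D$ the structure $J_\zeta$ is the given complex structure and $\nu=0$.

A **section** is a pair $(b,u)$ with $u:\mathbf P_b\to\overline X$ and $\bar\partial_Ju=\nu$. Its graph is pseudo-holomorphic in $\mathbf P\times\overline X$, for an almost complex structure that is tame when the perturbation is small. So a sequence of sections of one class has a subsequence converging to a **stable section**. This consists of a section together with trees of $J_\zeta$-holomorphic bubbles.

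We always fix a bound on the degree first, and then take the perturbation small.

**Lemma 4.1.** *Every stable section of class $\beta\in P$ that meets $X'$ is contained in $X$, and all of its components have classes in $P$.*

*Proof.* Otherwise let the perturbation tend to zero and apply Gromov compactness to each component. The limit is a connected holomorphic curve of class $\beta$ that meets the closure of $X'$. It has degree zero on $\overline Z$, so it lies in one fiber of $\pi$. This contradicts the failure of either assertion. ∎

In particular every component has Chern number zero, and every bubble over $\mathbb D$ lies in $E$.

**Lemma 4.2.** *For a generic perturbation, the sections of class $\beta\in P$ form an oriented manifold of real dimension $2n+2a$. Consider countably many conditions, given by submanifolds, on $b$, on a finite jet of $u$ at $0$, and on the positions and images of finitely many other distinct points. For a generic perturbation all of them are met transversally.*

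*Proof.* Over $\mathbb D_b$ the linearized operator is the $\bar\partial$-operator of a holomorphic bundle. So we can solve the linearized equation there with any right hand side and any prescribed finite jets. Extend the solution smoothly over $\mathbf P_b$, with prescribed values at the remaining points. The error vanishes on $\mathbb D_b$ and the graph of $u$ is embedded, so the error is cancelled by a variation of $\nu$.

Hence the universal moduli space is regular and the evaluation maps on it are submersions. Now apply the Sard–Smale theorem as in [MS, Chapter 3]. ∎

We also choose $J$ generically outside $\mathbb D$. Then the simple $J_\zeta$-spheres with $\zeta\notin\mathbb D$, and the chains of distinct simple spheres over $\infty$, have their expected dimensions [MS, Chapter 6].

Fix a constraint, with $w$ general and, in cases (C2) and (C3), small. Let $\mathcal S_\beta$ be the manifold of regular solutions $(p,b,u)$, where $(b,u)$ is a section of class $\beta$ with $u(\infty)\in X'$.

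**Proposition 4.3.** *The map $\mathcal S_\beta\to T\times B\times X'$ given by $(p,b,u)\mapsto(p,b,u(\infty))$ is a pseudocycle. Its class in $H^{2k}(T\times B\times X)$ does not depend on the perturbation.*

*Proof.* Consider the stable limit of a divergent sequence, and let $u$ be its section component. It is enough to show that $(p,b,u)$ satisfies conditions of total codimension greater than $k$. By Lemma 4.2, the arc of $u$ at $0$ is not negligible.

*Step 1: the points where the constraint is imposed.* If there is no bubble at these points, then $u$ satisfies the constraint. This has codimension $k$, or more if the solution is not regular. If there is a bubble, the codimension is greater than $k$ in each case:

* For (C0) and (C1) this is Lemma 3.4, applied to $C$ or to the components of $V_w$.
* For (C2), suppose that $r$ of the points $ws_j(b)$ lie at the bubble. Their coincidence has codimension $r-1$ in $B$, and $u$ meets $E$ at that point. So $r$ conditions are replaced by at least $r+1$.
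* For (C3), the pair $(p_1,u(0))$ or $(p_2,u(w))$ lies in $E\times_ZE$, which has smaller dimension than the diagonal.

*Step 2: other bubbles.* Each of these adds at least $1$ to the codimension. If a bubble lies over a point of $\mathbb D_b$, then $u$ meets $E$ at a point which is free to move. This has codimension at least $2-1$. Outside $\mathbb D$, the simple spheres of Chern number zero sweep out a set of real codimension $4$, and the same count applies.

Finally, the limit of the points $u_i(\infty)$ may differ from $u(\infty)$. Then the two are joined by a chain of distinct simple spheres, and each sphere lowers the real dimension by $2$.

The same counts apply to a generic path of perturbations, so the class is independent of the perturbation. ∎

Define $\phi=\sum_\beta Q^\beta[\mathcal S_\beta]$. We view it as a correspondence $H^*(T)\to H^*(B\times X)\otimes\Lambda$. For (C0) we write $\phi(C)$, and we extend this linearly to cycles.

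For (C1), the class $\phi(V_w)$ is the same for all general $w$. Indeed it is the restriction to $\{w\}$ of the class attached to the graph of $f$, which is a cylinder in $(\mathbb P^1\times T)\times\mathcal J$.

**Lemma 4.4.** *For (C2) we have $\phi=\nabla_{D_1}\cdots\nabla_{D_k}1$ in $H^*(B\times X)\otimes\Lambda$. For (C3), $\phi$ is the correspondence $\alpha\otimes\alpha'\mapsto\alpha|_X*\alpha'|_X$.*

*Proof.* We use two standard facts. Algebraic and symplectic Gromov–Witten invariants agree [Si]. If, for some tame almost complex structure, all stable maps meeting the given cycles are embedded regular spheres meeting them transversally, then the invariant is their signed number [LT].

For (C2) and (C3), the counts in Proposition 4.3 apply to every stable section satisfying the constraint, whether or not it is a limit of smooth ones. So the value of $\phi$ on a generic cycle in $T\times B\times X'$ is a Gromov–Witten invariant of $\mathbf P\times\overline X$. For (C3) it is the three point invariant of $X$, computed with graphs as in [RT].

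For (C2), the divisors $\{t=ws_j\}$ are homologous to the zero section. So we obtain the $\mathbb C^*$-equivariant invariant of $\mathbb P^1\times\overline X$ in degree $(1,\beta)$, with insertions $[0]\times D_j$ and $[\infty]\times\alpha$, where $\alpha$ is the test class. Let $S(z)$ be Givental's fundamental solution, so that the $J$-function is $S(z)1$ and differentiation of $S(z)$ corresponds to $\nabla$. Virtual localization, as in [G2], evaluates the invariant as
$$\big(S(z)\nabla_{D_1}\cdots\nabla_{D_k}1,\ S(-z)\alpha\big).$$
The identity $(S(z)\,\cdot\,,S(-z)\,\cdot\,)=(\cdot\,,\cdot)$ finishes the proof. ∎

### 4.2. Specializing a Constraint

**Proposition 4.5.** *For (C1), (C2) and (C3) we have $\phi=\sum_\beta Q^\beta\phi(C_\beta)$, where the $C_\beta$ are the limit cycles.*

*Proof.* We proceed in four steps. Step 1 finds the limits of the solutions as $w\to0$. Step 2 describes the solutions near such a limit by a finite dimensional intersection problem, which takes the place of a gluing theorem. Step 3 compares signs, and Step 4 does the count.

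*Step 1.* Fix a class $\beta_1\in P$ and a sequence of general values $w_i\to0$. Fix a generic perturbation and a generic map $A\to T\times B\times X'$ from a closed oriented manifold of real dimension $2k$. We count the solutions of class $\beta_1$ with parameter $w_i$ that lie over points of $A$.

Take a stable limit of such solutions as $i\to\infty$, and let $u_0$ be its section component. Its arc at $0$ is a limit of the constraint, so by Lemma 3.4 it satisfies a condition of codimension at least $k$. By Step 2 of the proof of Proposition 4.3, there are no bubbles away from $0$. For the same dimension reason, the arc is a general point of one of the cylinders $C'$. So $u_0$ is one of the finitely many sections counted by the value of $\phi(C')$ on $A$. Its class is $\beta_1-\beta$, where $\beta\in P$ is the class of the bubbles.

It is enough to show, for every such section and large $i$, that the signed number of solutions of class $\beta_1$ near $u_0$ is the sign of $u_0$ times the coefficient of $C'$ in $C_\beta$.

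For (C1) with $\beta=0$ the convergence is smooth. The claim then follows by intersecting the manifold of sections with the family of cycles $V_w$ in a jet space. In all other cases we use the model chosen for $C'$.

*Step 2.* Choose a disc $\Delta$ of rational radius such that $2\Delta$ lies in the interior of $\mathbb D$, $u_0(2\Delta)\subset X_U$, and $g\circ u_0$ has no zeros in $2\Delta\setminus0$. Let $\mathcal B$ be the space of pairs $(b,v)$ such that:

* $v$ solves the perturbed equation on $\mathbf P_b\setminus\frac12\Delta$;
* $v$ maps $2\Delta\setminus\frac12\Delta$ into $X_U\setminus\{g=0\}$;
* $x\circ v$ extends to a holomorphic map $x_v:2\Delta\to\mathbb C^n$.

Since $x$ is étale along the annulus, $\mathcal B$ is locally the space of pseudo-holomorphic sections of a fibration whose fiber over $2\Delta$ has been replaced by $\mathbb C^n$. The proof of Lemma 4.2 applies to it. At $u_0$ its linearized operator acts on a bundle containing $u_0^*TX$ with colength $r$, where $r$ is as in Lemma 3.3(2). So near $u_0$ the space $\mathcal B$ is an oriented manifold of real dimension $2(n+a+r)$.

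Let $\mathcal B_A$ be the fiber product of $\mathcal B$ and $A$ over $B\times X'$. It has real dimension $2(k+r)$, and it has a map $p$ to $T$. Let $\widehat{\mathcal B}$ be the product of $\mathcal B_A$ with the space of pairs $(q,\bar y)$. It has real dimension $2(k+c)$. Near the point $o$ defined by $u_0$, put
$$\iota_w:\widehat{\mathcal B}\to T\times\mathbb A,\qquad \iota_w=(p,\ w,\ b,\ q,\ x_v\bmod qh,\ \bar y).$$
This map is smooth in all variables, including $w$.

Let $\mu=\mu_0+\beta$. By Lemma 3.3(1) and (3), a point of $\iota_w^{-1}(\mathcal A_\mu)$ near $o$ determines a disc of type $\mu$ that satisfies the constraint and agrees with $v$ along $\partial\Delta$. So these points correspond exactly to the solutions of class $\beta_1$ that are close to $u_0$ away from $0$.

*Step 3.* Fix $w$. Let $\mathcal N$ be a complex submanifold of codimension $k$ in $T\times B_0\times\mathrm{Hol}(\Delta,X)$. Suppose that $\Theta$ identifies it locally with $G'\times\mathcal O^n$, where $G'$ is smooth. We claim that $\iota_w$ meets $G'$ transversally if and only if the sections over $A$ meet $\mathcal N$ transversally, and that the signs agree.

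In the coordinates $(p,b,q,\bar y,x)$, the set $G'\times\mathcal O^n$ is the graph of a holomorphic map over the image $x(\mathcal N)\subset T\times B_0\times\mathcal O^n$. So intersecting $\widehat{\mathcal B}$ with $G'$ is the same as intersecting $\mathcal B_A$ with $x(\mathcal N)$.

We can first intersect $\mathcal B$ with $x(\mathrm{Hol}(\Delta,X))$, which is a complex submanifold of codimension $r$. This gives the manifold of sections, and the intersection is transverse because sections are regular. It gives the usual orientation, because the two linearized operators differ by a complex linear modification over $\Delta$ and can be deformed together to complex linear operators. This proves the claim.

*Step 4.* By $(*)$ and Step 3, $\iota_0$ meets $G$ transversally at $o$, with the sign of $u_0$. Choose a small closed ball around $o$ on which $\iota_0$ meets $\mathcal G$ only at $o$. For small $w$, the image of its boundary under $\iota_w$ avoids $\overline{\mathcal A}_\mu$. So the intersection number of the ball with the codimension $c+k$ cycle of $\overline{\mathcal A}_\mu$ is independent of $w$. At $w=0$ it is $m_\beta(C')$ times the sign of $u_0$.

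For $w=w_i$ the fiber of $\overline{\mathcal A}_\mu$ is generically reduced. There are only countably many choices of model, of $\Delta$ and of $i$. So we may assume, by the proof of Lemma 4.2, that $\iota_{w_i}$ is transverse to a stratification of this fiber. It then meets the fiber only at smooth points that lie in $\mathcal A_\mu$.

These points are regular solutions. At each of them $\Theta$ is an immersion between manifolds of the same codimension, so Step 3 applies. Hence the intersection number is the signed number of solutions near $u_0$. ∎

**Corollary 4.6.** *Let $f$ be a non-zero rational function on a closed irreducible cylinder $V$. Then $\phi(\operatorname{div}f)$ is a finite sum of terms $Q^\beta\phi(C)$, where $\beta\neq0$ and every component of the cycle $C$ is strictly deeper than $V$.*

*Proof.* We may assume that $f$ is not constant. Apply Proposition 4.5 to $f$ and to $1/f$, subtract, and use Lemma 3.6. ∎

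## 5. Finite Generation

Let $\mathcal M\subset H^*(B\times X)\otimes\Lambda$ be the $R$-module generated by the images of the correspondences $\phi(C)$, for all $T$ and all cycles $C$ in $T\times\mathcal J$.

Let $S\subset\mathcal J_N$ be smooth, irreducible and locally closed, and let $\widehat S$ be a smooth projective compactification of $S$. Let $\Gamma_S\subset\widehat S\times\mathcal J$ be the closure of the set of pairs $(s,\gamma)$ such that $s\in S$ is the $N$-jet of $\gamma$.

**Lemma 5.1.** *Let $C\subset T\times\mathcal J$ be a closed irreducible cylinder whose general point lies over $S$. Then $\phi(C)$ is a finite sum of terms of the following kinds.*

1. *$\phi(\Gamma_S)\circ[Y]$, where $Y$ is an algebraic cycle on $T\times\widehat S$.*
2. *$\phi(C')$, where $C'$ lies over $\overline S\setminus S$ and $\overline S$ is the closure of $S$ in $\mathcal J_N$.*
3. *$Q^\beta\phi(C')$, where $\beta\neq0$ and $C'$ is strictly deeper than the cylinder over $S$.*

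*Proof. Step 1.* For a cycle $Y$ on $T\times\widehat S$, let $C_Y$ be the closure in $T\times\mathcal J$ of the pullback of $Y|_{T\times S}$. We claim that there is a finite partition of $\widehat S$ into subvarieties $\Sigma$ such that
$$\phi(C_Y)=\phi(\Gamma_S)\circ[Y]$$
whenever $Y$ meets every $T\times\Sigma$ properly.

The proof of Proposition 4.3 covers the limit set for $\Gamma_S$ using finitely many cylinders $\Xi\subset\widehat S\times\mathcal J$. Either $\Xi$ has larger codimension than $\Gamma_S$, or $\Xi=\Gamma_S$ and there is a bubble away from $0$. Choose the partition so that $S$ is a union of parts, and so that the fibers of each $\Xi$ have constant codimension over each part. Then for $Y$ irreducible and as above, the codimension of $Y\times_{\widehat S}\Xi$ in $Y\times\mathcal J$ is at least the codimension of $\Xi$.

Take the product of the pseudocycle for $\Gamma_S$ with the smooth locus of $Y$, and intersect it with the diagonal of $\widehat S\times\widehat S$. By Lemma 4.2 and the last paragraph, for a generic perturbation this intersection is transverse and the limit set meets the diagonal in real codimension at least $2$. So the intersection represents the restricted class, by Section 2.1. Its projection to $T\times B\times X'$ is the pseudocycle for $C_Y$, up to a subset of smaller dimension. This proves the claim.

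*Step 2.* Choose $N'\ge N$ such that $C$ is defined in $T\times\mathcal J_{N'}$. Over $T\times S$ this space is a tower of affine bundles. So the restriction of $C$ to it is rationally equivalent to the pullback of a cycle on $T\times S$ [Fu, Proposition 1.9]. Take the closure of that cycle in $T\times\widehat S$. By Chow's moving lemma [Fu, §11.4], the closure is rationally equivalent to a cycle $Y$ as in Step 1. Taking closures in $T\times\mathcal J_{N'}$ gives
$$C=C_Y+\sum_i\operatorname{div}f_i+C',$$
where $C'$ lies over $\overline S\setminus S$ and each $f_i$ is a rational function on a cylinder lying over $\overline S$. Now apply $\phi$ and use Corollary 4.6. ∎

**Proposition 5.2.** *The $R$-module $\mathcal M$ is finitely generated.*

*Proof.* Choose $N$ so that the arcs of depth greater than $N$ have codimension greater than $n+a$. By Lemma 4.2 no section has such an arc. So $\phi$ vanishes on cylinders of depth greater than $N$.

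The remaining arcs lie over an open subset of $\mathcal J_N$. Partition it into smooth irreducible locally closed sets $S_1,\dots,S_l$ of constant depth. We can choose and order them so that the depth is non-decreasing and each $S_j\cup\dots\cup S_l$ is closed in this open subset.

Let $\mathcal M_j\subset\mathcal M$ be generated by the cylinders whose general point lies over $S_j\cup\dots\cup S_l$. Then $\mathcal M_1=\mathcal M$ and $\mathcal M_{l+1}=0$. By Lemma 5.1,
$$\mathcal M_j=R\cdot\phi(\Gamma_{S_j})\big(H^*(\widehat S_j)\big)+\mathcal M_{j+1}.$$
Each $H^*(\widehat S_j)$ is finite dimensional, so the proposition follows. ∎

Now take $S=\mathcal J_0=B\times X$ and $\widehat S=B\times\overline X$. Put
$$\Phi=\phi(\Gamma_S):H^*(B\times\overline X)\to H^*(B\times X)\otimes\Lambda .$$
This map preserves degrees. It commutes with multiplication by $z$, since the two projections of its pseudocycle to $B$ agree.

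**Corollary 5.3.** *There is $\delta\in R$ with constant term $1$ such that $\delta\mathcal M\subset R\cdot\operatorname{im}\Phi$.*

*Proof.* For this choice of $S$, Lemma 5.1 gives $\mathcal M=R\cdot\operatorname{im}\Phi+\mathfrak m\mathcal M$. So the finitely generated module $\mathcal M/R\cdot\operatorname{im}\Phi$ is equal to $\mathfrak m$ times itself. By the determinant trick it is annihilated by an element of $1+\mathfrak m$. ∎

*Proof of Theorem 1.1.* (1) Fix $k_0$ and take $a\ge k_0$. Then the truncation $z^{a+1}=0$ has no effect in degrees up to $2k_0$. Let $k\le k_0$. By linearity we may assume that $D_1,\dots,D_k$ are general very ample divisors. By Lemma 4.4, Proposition 4.5 and Lemma 3.6, the element $\nabla_{D_1}\cdots\nabla_{D_k}1$ lies in $\mathcal M$. It has degree $2k$, so
$$\delta\,z^{k_0-k}\,\nabla_{D_1}\cdots\nabla_{D_k}1\ \in\ R\cdot\Phi\big(H^{2k_0}(B\times\overline X)\big).$$
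The module on the right has at most $h_0=\dim H^{\mathrm{even}}(\overline X)$ generators. The ring $R$ is a domain, so any $h_0+1$ of our elements with $k\le k_0$ are linearly dependent over $R[z]$. The number $h_0$ does not depend on $k_0$, and this proves (1).

(2) Take $k=k_0=n$ and put $z=0$. This shows that $\delta\cdot D_1*\cdots*D_n$ lies in $R\cdot\Phi(\mathrm{pt})|_{z=0}$. The coefficient of $Q^\beta$ in $\int_X\Phi(\mathrm{pt})|_{z=0}$ counts sections of class $\beta$, with $b$ fixed, that pass through a general point of $X$ at $0$.

For $\beta\ne0$ and a small perturbation, every section of class $\beta$ lies near $E$, by Gromov compactness. So this coefficient is zero. Hence $\delta\int_XD_1*\cdots*D_n$ lies in $R$. ∎

*Proof of Theorem 1.2.* Let $B$ be a point. By Lemma 4.4, Proposition 4.5 and Lemma 3.6 for (C3), we have $\alpha*\alpha'\in\mathcal M$ for all $\alpha,\alpha'\in\mathbf H$. Forgetting the second point turns the pseudocycle for (C3) into the pseudocycle for $\Phi$. So $\Phi(\alpha)=\alpha|_X*1=\alpha|_X$, and $\operatorname{im}\Phi=\mathbf H$. Now apply Corollary 5.3. ∎

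## 6. Conical Symplectic Resolutions

A **conical symplectic resolution** is a smooth variety $X$ with an algebraic symplectic form, such that $X\to Z=\operatorname{Spec}\mathcal O(X)$ is projective and birational, together with an action of a torus $\mathbb T$ that scales the form by a character. We require that some one parameter subgroup of $\mathbb T$ contracts $Z$ to a point and scales the form with positive weight. Every complete curve in $X$ is contracted. We use two known results.

* The map $X\to Z$ is semismall, which means that $\dim X\times_ZX\le\dim X$ (Kaledin [Ka]).
* There is a smooth $\mathbb T$-equivariant morphism $\mathcal X\to\mathbb C$ with central fiber $X$ and the following properties. The map $\mathcal X\to\mathcal Z=\operatorname{Spec}\mathcal O(\mathcal X)$ is projective, it restricts to $X\to Z$ over $0$, and it is an isomorphism elsewhere. The one parameter subgroup contracts $\mathcal Z$ to a point. This family is the restriction of Namikawa's universal Poisson deformation to the line spanned by an ample class [N]; see also [BPW, §2].

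*Proof of Corollary 1.3.* The exceptional locus $E$ of $\mathcal X\to\mathcal Z$ is a proper closed subset of the divisor $X$, so it has codimension at least $2$. The bundle $K_{\mathcal X}$ is trivial on $X$. Also
$$\dim E\times_{\mathcal Z}E\le\dim X<\dim\mathcal X.$$
So $\mathcal X\to\mathcal Z$ satisfies the hypotheses of Theorem 1.2.

Both $X$ and $\mathcal X$ retract onto the projective fiber over the vertex. So they have the same cohomology, and this cohomology is pure. It follows that $H^*_{\mathbb T}(\mathcal X)=H^*_{\mathbb T}(X)$ is a finitely generated free $H^*_{\mathbb T}(\mathrm{pt})$-module. Virtual classes commute with restriction to a fiber of a smooth family, so the two equivariant quantum products agree.

Let $\mathcal X_N$ and $\mathcal Z_N$ be the bundles with fibers $\mathcal X$ and $\mathcal Z$ associated to the standard $\mathbb T$-torsor over $(\mathbb P^N)^{\dim\mathbb T}$. The map $\mathcal X_N\to\mathcal Z_N$ again satisfies the hypotheses of Theorem 1.2. The cohomology of $\mathcal X_N$ is pure, so by [De] it is the image of the cohomology of a smooth compactification. Hence Theorem 1.2 applies to all of it.

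In degrees up to $2N$, the exceptional quantum product of $\mathcal X_N$ is the equivariant quantum product of $\mathcal X$. Choose a homogeneous basis of $H_{\mathbb T}^*(X)$, and take $N$ larger than the degree of any product of two basis elements. Then all structure constants lie in $\delta^{-1}R\otimes H^*_{\mathbb T}(\mathrm{pt})$. ∎
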